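\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{ithm}[subsection]{Theorem}
\newtheorem{icor}[subsection]{Corollary}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{Definition}[equation]{Definition}
\theoremstyle{definition}
\newtheorem{para}[equation]{}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\bQ}{\breve{\mathbb Q}_p}
\newcommand{\bE}{\breve E}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\Gg}{{\mathcal G}}
\newcommand{\Hh}{{\mathcal H}}
\newcommand{\Ii}{{\mathcal I}}
\newcommand{\Ll}{{\mathcal L}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\Mm}{{\mathcal M}}
\newcommand{\sS}{{\mathscr S}}
\newcommand{\sX}{{\mathscr X}}
\newcommand{\sY}{{\mathscr Y}}
\newcommand{\sP}{{\mathscr P}}
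\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\ff}{{\mathbf f}}
\newcommand{\eK}{{\sf K}}
\newcommand{\eE}{{\sf E}}
\newcommand{\Sh}{{\rm Sh}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\BdR}{{\mathbb B}_{\rm dR}}
\newcommand{\lps}{[\![}
\newcommand{\rps}{]\!]}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[A pointwise characterization of integral models]{A pointwise characterization of integral models of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To each $p$-adic point of a Shimura variety of dimension $d$ we attach an integer between $0$ and $d$, read off from its Galois representation. Two conditions on this integer determine a normal integral model with given integral points, at any prime and any level. We prove, for an arbitrary Shimura datum, that these conditions hold for the models which are canonical in the sense of Pappas or of Pappas and Rapoport. This strengthens both of their uniqueness theorems, and gives a pointwise criterion for extending a map from a normal scheme to a canonical model. The main step is to show, without using abelian varieties, that the EKOR strata of a canonical model contain no complete curves.
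\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
We show that the canonical integral model of a Shimura variety can be recognized from its set of integral points and one integer attached to each of these points. The characterization does not ask for a display or a shtuka over the model, and says nothing about its singularities.

We begin with what is known. At hyperspecial level, Milne \cite{Mi} singled out smooth models by an extension property, and Kisin \cite{Ki} constructed them for data of abelian type. At parahoric level, the models of Kisin, Pappas and Zhou \cite{KP}, \cite{KPZ} are usually singular. The first general characterization of such models is due to Pappas \cite[Theorem 1.3]{P}. It assumes that $p$ is odd, that the center has equal split ranks over $\Q$ and $\mathbb R$, and that the local datum has a suitable embedding in $\GL_n$. It states that at most one system of normal models has finite \'etale prime-to-$p$ transition maps, has the extension property for discrete valuation rings, and carries a locally universal display associated with the $p$-adic local system.

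Pappas and Rapoport \cite[Theorem 4.2.4]{PR} replaced displays by shtukas, and so dispensed with the embedding and with the condition on $p$. Their models are now known to exist for all data of abelian type (\cite{PR}, \cite{DHKZ}, \cite{DY}, \cite{MW}). Imai, Kato and Youcis \cite{IKY} and Madapusi and Youcis \cite{MY} characterized the model at a single hyperspecial level. The last paper also proves mapping properties, in which the relevant family, for example the shtuka, has to extend over the test scheme.

Each of these $p$-adic characterizations requires an object of integral $p$-adic Hodge theory over the whole model, which is universal at every closed point. Extension criteria that can be checked one point at a time are known for smooth test schemes over bases of small ramification (\cite[\S 1.1]{MY}, \cite{Ga}). For other test schemes, good reduction at every point is not enough, by examples which go back to Raynaud and Gabber (see \cite{VZ}, \cite{Ga}). We will see that one more integer is exactly what is missing.

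\subsection{}\label{ss:setup}
We now state our results. Let $(G,X)$ be any Shimura datum, with reflex field $\eE$, and put $d=\dim X$. Let $p$ be any prime, $v|p$ a place of $\eE$, and $E=\eE_v$. Let $\eK=\eK_p\eK^p$, where $\eK_p\subset G(\Q_p)$ is any compact open subgroup and $\eK^p$ is sufficiently small. Fix a facet $\ff$ of the building of $G^{\rm ad}(\bQ)$ which is stable under $\eK_p$ and under the Frobenius $\sigma$. Such a facet always exists; when $\eK_p$ is parahoric we take the one that defines it.

Let $F/\bE$ be finite and $x\in\Sh_\eK(F)$. The $p$-adic Galois representation at $x$ has a Breuil-Kisin-Fargues module, whose reduction gives an element $b_x\in G^{\rm ad}(\bQ)$. The \emph{displacement} of $x$ is
\[
\ell(x)=\min_{\fa}\ \dist\bigl(\fa,\, b_x\sigma(\fa)\bigr)\in\{0,1,\dots,d\}.
\]
Here $\fa$ runs over the alcoves whose closure contains $\ff$, and $\dist$ is the gallery distance. For the modular curve with hyperspecial level, $\ell$ is $1$ at the points of ordinary reduction and $0$ at the points of supersingular reduction.

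We call $x$ \emph{good} if it lifts to $\Sh_{\eK_p}=\varprojlim_{\eK^p}\Sh_{\eK_p\eK^p}$ over a finite extension of $F$. By a \emph{model} we mean a normal, separated, flat scheme of finite type over $\OO_{\eE,(v)}$, or over $\OO_E$, or over $\OO_{\bE}$. An $F$-point of its generic fiber is \emph{integral} if it extends over $\OO_F$. Consider the following conditions on a model $\sS$ of $\Sh_\eK$.
\begin{itemize}
\item[(A)] The integral points are the good points.
\item[(B)] For $x$ integral, $\ell(x)$ depends only on the reduction $\bar x\in\sS(\bar{\mathbb F}_p)$.
\item[(C)] The resulting function $\ell$ on $\sS(\bar{\mathbb F}_p)$ is not constant on any complete curve.
\end{itemize}

\begin{ithm}\label{thmA}
Up to unique isomorphism, $\Sh_\eK$ has at most one model which satisfies {\rm (A), (B)} and {\rm (C)}. Every model which satisfies {\rm (A)} and {\rm (B)} maps to it.
\end{ithm}

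The proof of this is elementary. The substance of the paper is that the three conditions are consequences of the earlier ones.

\begin{ithm}\label{thmB}
Let $\eK_p$ be parahoric, with no further condition on $(G,X)$ or $p$. If a system of models $\sS_\eK$ is canonical in the sense of \cite{P}, or in the sense of \cite{PR}, then each $\sS_\eK$ satisfies {\rm (A), (B)} and {\rm (C)}.
\end{ithm}

Together, these contain \cite[Theorem 1.3]{P} and \cite[Theorem 4.2.4]{PR}, and show that the two kinds of canonical model agree whenever both exist. They also give:

\begin{icor}\label{corC}
Let $\sS_\eK$ be as in Theorem \ref{thmB}.

a) Let $\sX$ be any normal, separated, flat scheme of finite type over the base. A morphism $f:\sX[1/p]\to\Sh_\eK$ extends to $\sX\to\sS_\eK$ if and only if, for all integral points $x$ of $\sX$, the point $f(x)$ is good and $\ell(f(x))$ depends only on $\bar x$.

b) The tubes of the points of $\sS_\eK(\bar{\mathbb F}_p)$ are the maximal connected Berkovich open subsets of $(\Sh_\eK\otimes\bE)^{\rm an}$ whose classical points are good and all have the same displacement.

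c) No EKOR stratum of $\sS_\eK$, and hence no central leaf, contains a complete curve.
\end{icor}

\begin{icor}\label{corD}
Let $(G,X)$ be of abelian type. For every $p$, every compact open $\eK_p$ and every $\ff$ as above, $\Sh_\eK$ has exactly one model over $\OO_E$ which satisfies {\rm (A), (B)} and {\rm (C)}.
\end{icor}

One could hope to remove $p$-adic Hodge theory altogether, and to characterize the model by its singularities, its Hecke action and the extension property for discrete valuation rings. This is false (Proposition \ref{prop:blowup}). One could also hope for a coarser invariant than $\ell$. However, for a projective model, an invariant with locally closed level sets for which Corollary \ref{corC} a) holds over $\OO_{\bE}$ takes at least $d+1$ values (Proposition \ref{prop:values}). In this sense $\ell$ is optimal. We construct no models beyond abelian type, and we do not show that (A), (B), (C) imply local universality in cases where no canonical model is known.

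\subsection{}
We comment on the proofs. Theorem \ref{thmA} follows by considering the closure of a graph, as in \cite[\S 7]{P}.

The difficulty in Theorem \ref{thmB} is (C). We first show that a crystal with constant displacement over a complete curve becomes constant on a profinite cover. This is a form of Raynaud's argument, used by Oort \cite{Oo} for the Ekedahl-Oort strata, carried out on a flag space as in \cite{EvdG}. For data of Hodge type one would now conclude by the ampleness of the Hodge bundle. Indeed, quasi-affineness of strata is known in many such cases; see \cite{Oo}, \cite{SYZ}.

For a general datum the axioms provide no ample line bundle on the model, so we use the ampleness of the canonical bundle of the \emph{generic} fiber. We lift the generic point of the curve to a point $z$ in characteristic zero whose Galois representation is constant. Local universality at a closed point $c$ of the curve shows that the value at $z$ of an automorphic form, suitably normalized, is a Witt vector with no pole at $c$. As the curve is complete, all these values are constant, and this is a contradiction. The point $z$ is modeled on the canonical lifts of Igusa varieties in the work of Caraiani and Scholze \cite{CS}. The action on deformation spaces used in \S\ref{ss:straight} also goes back to that work.

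\subsection{}
In \S 2 we collect facts about certain rings of series. In \S 3 we define the displacement and study crystals over complete curves. Two results on local Shimura varieties are shown in \S 4. In \S 5 we prove the mapping property and the absence of complete curves, for any variety with ample canonical bundle and a versal model. We apply this to Shimura varieties in \S 6, and discuss optimality in \S 7.

\subsection{Notations}
We put $k=\bar{\mathbb F}_p$, $W=W(k)$, $\bQ=W[1/p]$, and $\OO=\OO_{\bE}$, with uniformizer $\pi$. The letter $F$ denotes a finite extension of $\bE$ in a fixed algebraic closure. A complete curve in a $k$-scheme is an irreducible closed subset of dimension one which is proper over $k$. Products of $v$-sheaves are over $\Spd k$, and a subscript $\eta$ denotes the generic fiber. The literature has several conventions for the sign of $\mu$ and for Frobenius twists of crystals. None of them affects the displacement.

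\section{Algebraic preliminaries}

\subsection{Series with fractional exponents}

\begin{para}\label{par:RV}
Let $V$ be the $t$-adic completion of $k[t^{1/p^\infty}]$, regarded as an $\OO$-algebra through $k$, and put $T=[t]\in W(V)$. Let $(R,\fm)$ be a complete Noetherian local $\OO$-algebra with residue field $k$. For a finite $R$-module $Q$, set
\[
Q_V=\varprojlim\nolimits_n\, (Q/\fm^nQ)\otimes_W W(V).
\]
This functor is exact by the Artin-Rees lemma, so $Q_V=Q\otimes_RR_V$. Since $W_n(V)$ is the $T$-adic completion of $W_n(k)[T^{1/p^\infty}]$, the ring $R_V$ consists of the series
\[
\sum\nolimits_{a\in\Z[1/p],\ a\geq0} r_aT^a,\qquad r_a\in R,
\]
such that the $r_a$ with $a$ in any bounded interval tend to $0$ in the $\fm$-adic topology. We have $\OO_V=\OO\otimes_WW(V)$.

A local $\OO$-homomorphism $g:R\to V$ extends to $R_V\to V$ by $\sum r_aT^a\mapsto\sum g(r_a)t^a$. Denote the kernel by $J$. Write $R=\OO\lps x_1,\dots,x_n\rps/I$ and put $y_i=x_i-[g(x_i)]$. The ring $\OO_V$ is $T$-adically complete, and $[g(x_i)]$ is divisible by a positive power of $T$. Hence $\OO_V\lps x\rps=\OO_V\lps y\rps$, and
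\begin{equation}\label{eq:RV}
R_V=\OO_V\lps y_1,\dots,y_n\rps/(I),\qquad J=(\pi,y_1,\dots,y_n).
\end{equation}
\end{para}

By an \emph{integral function} on a $v$-sheaf over $\Spd\OO$ we mean a section of the sheaf $S\mapsto\OO^+(S^\sharp)$, where $S^\sharp$ is the untilt. Elements of $R_V$ give integral functions on $\Spd R\times\Spd V$.

\begin{prop}\label{prop:functions}
Assume that $R$ is normal and flat over $\OO$, and that $R[1/p]$ is regular.

a) Every integral function on $(\Spd R)_\eta\times\Spd V$ is given by a unique element of $R_V$.

b) Let $g:R\to V$ be as above, with $g(\fm)\neq0$. If an integral function on $\Spd R\times\Spd V$ vanishes on the graph of $g$, then the corresponding element of $R_V$ lies in $J$.
\end{prop}

\begin{proof}
Let $h$ be the function. Let $S$ be an affinoid perfectoid space over $(\Spd R)_\eta$ in case a), and over $\Spd R$ in case b), with untilt $\Spa(A,A^+)$. The untilt of $S\times\Spd V$ is the perfectoid open unit disc over $A$, with coordinate $T$. On it, $h$ has a unique expansion $\sum h_aT^a$. Here $h_a\in A^\circ$, and the $h_a$ with $a$ bounded tend to $0$. The coefficients are functorial in $S$.

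The rigid space $\Spf(R)_\eta$ is smooth, so the sections of its completed pro-\'etale structure sheaf are the analytic functions \cite[Cor. 6.19]{Sch}. As $R$ is normal, the analytic functions bounded by $1$ are the elements of $R$ \cite[Theorem 7.4.1]{dJ}. So on the generic fiber $h_a$ is given by a unique $r_a\in R$. Fix a non-empty affinoid open subset of $\Spf(R)_\eta$. Taking for $S$ a cover of it, we see that the $r_a$ with $a$ bounded tend to $0$ for its supremum norm $|\cdot|$. The ideals $\{r\in R: |r|\leq|p|^n\}$ have zero intersection, since $R$ is a domain. By Chevalley's lemma, every power of $\fm$ contains one of them. Hence $\sum r_aT^a\in R_V$, which shows a).

For b), choose $u\in\fm$ with $g(u)\neq0$. The function $uh_a$ is topologically nilpotent, so it is a morphism $\Spd R\to\Spd\OO\lps x\rps$. The passage to $v$-sheaves is fully faithful on normal flat formal $\OO$-schemes which are locally formally of finite type \cite[Prop. 18.4.1]{SW}. Thus $uh_a$ is given on all of $\Spd R$ by an element of $R$, which must be $ur_a$. So $h_a$ takes the value $g(r_a)$ at the point $\Spa(V[1/t],V)\to\Spd R$ defined by $g$. Putting $T=t$, we obtain $\sum g(r_a)t^a=0$.
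\end{proof}

\subsection{Places of a curve}\label{ss:places}

Let $C$ be a smooth projective connected curve over $k$, and let $\Omega$ be an algebraically closed extension of $k(C)$ with the cardinality of the continuum. A \emph{place} $\nu$ consists of a point $c\in C(k)$, an identification $\hat\OO_{C,c}=k\lps t\rps$, and an embedding $V\hookrightarrow\Omega$ of $\OO_{C,c}$-algebras. Every $c$ occurs. We write $V_\nu$ for the image of $V$, and we put $\OO_\Omega=\OO\otimes_WW(\Omega)$ and $F_\Omega=F\otimes_WW(\Omega)$.

\begin{lemma}\label{lem:places}
In the field $F_\Omega$ we have $\bigcap_\nu F\otimes_WW(V_\nu)=F$.
\end{lemma}

\begin{proof}
Using a basis of $F$ over $\bQ$ and Teichm\"uller expansions, we reduce to showing that the ring $V_0=\bigcap_\nu V_\nu$ is $k$. It is stable under ${\rm Aut}(\Omega/k(C))$, and $V_0\cap k(C)=\bigcap_c\OO_{C,c}=k$. Suppose that $a\in V_0$ is transcendental over $k(C)$. Then $f/a$ is a conjugate of $a$ for every $f\in k(C)^\times$, so $f\in V_0$, which is absurd. Hence each $a\in V_0$ is algebraic over $k(C)$. The coefficients of its minimal polynomial lie in $V_0\cap k(C)=k$, and so $a\in k$.
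\end{proof}

\section{Crystals with $\Gg$-structure}

In this section and the next two, $G$ is a connected reductive group over $\Q_p$. We let $\Gg$ be the parahoric group scheme over $\Z_p$ defined by a $\sigma$-stable facet $\ff$ of the building of $G^{\rm ad}(\bQ)$.

\subsection{The displacement}

\begin{para}\label{par:disp}
For $b\in G(\bQ)$, let $\ell(b)$ be the minimum of $\dist(\fa,b\sigma(\fa))$ over the alcoves $\fa$ whose closure contains $\ff$. It depends only on the image of $b$ in the adjoint group. Clearly
\begin{equation}\label{eq:inv}
\ell(g^{-1}b\sigma(g))=\ell(b)=\ell(\sigma(b))\qquad\text{if } g\ff=\ff.
\end{equation}
The pro-unipotent radical of $\Gg(W)$ fixes all these alcoves, so multiplying $b$ on either side by one of its elements does not change $\ell(b)$. These multiplications, together with $\sigma$-conjugation by $\Gg(W)$, generate the equivalence relation which defines the EKOR strata \cite[\S 6]{HR}. So $\ell(b)$ depends only on the EKOR type of $b$.
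\end{para}

\begin{para}\label{par:flag}
A \emph{$\Gg$-crystal} over a perfect $k$-algebra $A$ is a $\Gg$-torsor $P$ over $W(A)$ with an isomorphism $\Phi:\sigma^*P[1/p]\xrightarrow{\sim}P[1/p]$. We may view $P$ as a torsor under the positive loop group $L^+\Gg$, and so extend the definition to perfect schemes (see \cite{Zhu}). An element $b$ gives a constant crystal $P_b$, and every crystal over $k$ is of this form. We put $\ell(P_b)=\ell(b)$.

By Lang's theorem, one of the alcoves above is $\sigma$-stable. Let $\Ii$ be its Iwahori group scheme over $\Z_p$. Suppose that $P$ is a $\Gg$-crystal over the perfection of a $k$-scheme $Y_0$ of finite type. Then $\mathcal F=P/L^+\Ii$ is the perfection of a proper $Y_0$-scheme. A point of $\mathcal F$ gives an $\Ii$-crystal, and the relative position of its Frobenius is an element $w$ of the Iwahori-Weyl group. The locus $\mathcal F_{\leq m}$ where $w$ has length at most $m$ is closed, by the closure relations between Schubert cells. By definition, $\ell(P_y)$ is the least length which occurs over $y\in Y_0(k)$. Hence $\{y:\ell(P_y)\leq m\}$ is closed.
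\end{para}

\subsection{Crystals over complete curves}

\begin{prop}\label{prop:curve}
Let $C_0$ be a smooth projective connected curve over $k$, and let $P$ be a $\Gg$-crystal over its perfection. Assume that $\ell(P_c)$ does not depend on $c\in C_0(k)$. Then there are a finite cover $C\to C_0$ by a smooth projective connected curve and an element $b\in G(\bQ)$ such that, for each $c\in C(k)$, the pull-back of $P$ along $\hat\OO_{C,c}=k\lps t\rps\subset V$ is isomorphic to $P_b$.
\end{prop}

\begin{proof}
Let $m$ be the common value. Then $\mathcal F_{\leq m}$ surjects onto $C_0$, and $\mathcal F_{\leq m-1}$ is empty. Let $C$ be the normalization of a complete curve in $\mathcal F_{\leq m}$ which dominates $C_0$. Over $C^{\rm perf}$, the crystal $P$ comes from an $\Ii$-crystal $P'$ whose relative position has length $m$ at every point. Under specialization the relative position can only go down in the Bruhat order. So it is a constant $w$.

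Let $\mathsf T$ be the reductive quotient of $\Ii\otimes\mathbb F_p$, which is a torus. Let $\lambda\in X_*(\mathsf T_k)\otimes\Q$ be the degree of the $\mathsf T$-torsor over $C^{\rm perf}$ induced by $P'$. The torsor induced by $\sigma^*P'$ has degree $p\,\varsigma(\lambda)$, where $\varsigma$ is given by the Galois action. The torsors $P'$ and $\sigma^*P'$ have a common reduction to $L^+\Ii\cap\dot wL^+\Ii\dot w^{-1}$, and the two maps from this group to $\mathsf T$ differ by the action of $w$. Hence $\lambda=p\cdot w\varsigma(\lambda)$. As $w\varsigma$ acts on $X_*(\mathsf T_k)$ with finite order, $\lambda=0$.

Let $\tilde C$ be the perfection of the universal pro-finite \'etale cover of $C$. Since $k=\bar{\mathbb F}_p$, a line bundle of degree zero on $C^{\rm perf}$ has finite order prime to $p$. So our $\mathsf T$-torsor is trivial over $\tilde C$. For every finite \'etale cover $C'$ of $C$ we have $H^1(C'^{\,\rm perf},\OO)=H^1_{\text{\'et}}(C',\mathbb F_p)\otimes k$, and therefore $H^1(\tilde C,\OO)=0$. The kernel of $L^+\Ii\to\mathsf T^{\rm perf}$ is, over $k$, an inverse limit of successive extensions of copies of $\mathbb G_a^{\rm perf}$. Lifting a section step by step, we find that the torsor $P'$ is trivial over $\tilde C$. Now $\Phi$ is an element of $G(\Gamma(\tilde C,W\OO)[1/p])$. This group is $G(\bQ)$, because $\Gamma(\tilde C,\OO)=k$. So $P$ is constant over $\tilde C$. Finally, each $\Spec V\to C$ in the statement lifts to $\tilde C$.
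\end{proof}

\subsection{De Rham covers}\label{ss:dR}

Let $\{\mu\}$ be a conjugacy class of minuscule cocharacters of $G$, defined over $E$, with flag variety $X_\mu$. Let $Y$ be a smooth variety over $\bE$, and let $\Ll$ be a pro-\'etale $\Gg(\Z_p)$-cover of $Y$ which is de Rham, with Hodge filtration of type $\mu$. By \cite[\S 2.6]{PR}, it defines a $\Gg$-shtuka $\sP_Y$ over $Y^\Diamond$, bounded by $\mu$, from which $\Ll$ can be recovered.

A $\Gg$-shtuka over an algebraically closed perfectoid field extends uniquely to a Breuil-Kisin-Fargues $\Gg$-module over $A_{\rm inf}$. (This is \cite[Prop. 2.4.6]{PR}; it rests on theorems of Fargues and of Ansch\"utz \cite{An}.) Apply this to $\sP_Y$ at a geometric point over $x\in Y(F)$, and reduce along $A_{\rm inf}\to W$. We obtain a $\Gg$-crystal $P_{b_x}$ over $k$, and we set
\[
\ell(x)=\ell(b_x).
\]
This depends only on the Galois representation $x^*\Ll$, and is unchanged by enlarging $F$.

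After enlarging $F$, we can reduce $x^*\Ll$ to $\Ii(\Z_p)$. The relative position of the resulting $\Ii$-crystal is $\mu$-admissible, since the special fiber of the $v$-sheaf local model is the admissible locus \cite[Theorem 6.16]{AGLR}. Hence $0\leq\ell(x)\leq\dim X_\mu$.

\section{Local Shimura varieties}

\subsection{Recollections}\label{ss:lsv}

\begin{para}
Let $\Hh$ be a parahoric group scheme with generic fiber $H$, and let $\mu$ be a minuscule cocharacter of $H$. Let $b\in H(\bQ)$ be such that the shtuka $\sP_b$ over $\Spd k$ given by $P_b$ is bounded by $\mu$. We recall some facts from \cite[Lectures 23--25]{SW}, \cite{Gl} and \cite[\S 3]{PR}.

The integral local Shimura variety $\Mm=\Mm^{\rm int}_{\Hh,b,\mu}$ is a $v$-sheaf over $\Spd\OO$. Its $S$-points are the $\Hh$-shtukas over $S$, bounded by $\mu$, with a \emph{framing}. This is a Frobenius equivariant isomorphism with $\sP_b$ over $\mathcal Y_{[r,\infty)}(S)$, for $r\gg0$. The shtuka $\sP_b$ gives a base point $x_0$. Let $\tilde H_b$ be the sheaf of Frobenius equivariant automorphisms of $\sP_b$ over $\mathcal Y_{[r,\infty)}$, $r\gg0$. It acts on $\Mm$ by changing the framing, and it contains the $\sigma$-centralizer $J_b(\Q_p)$.

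The generic fiber of $\Mm$ is a smooth rigid space $M$, with an \'etale period map to the flag variety. It classifies pro-\'etale $\Hh(\Z_p)$-torsors together with a modification of type $\mu$, at the untilt, between the associated $H$-bundle on the Fargues-Fontaine curve and the bundle $\mathcal E_b$. We write $\LL$ for the tautological torsor.
\end{para}

\begin{para}\label{par:sp}
Let $m$ be a geometric point of $\Mm$ of rank one. The framing extends its shtuka over the point $\infty$ of $\mathcal Y_{[0,\infty]}$. The result extends over $A_{\rm inf}$, and its reduction is a crystal with a quasi-isogeny to $P_b$. This is the specialization $\spe(m)$, a point of the affine Deligne-Lusztig variety. The formal completion $\widehat\Mm$ at $x_0$ is the subsheaf of those maps to $\Mm$ whose rank one geometric points all specialize to $x_0$.

Over such a point, restriction from $\varphi$-modules on $\mathcal Y_{[r,\infty]}$ to $\varphi$-modules on $\mathcal Y_{[r,\infty)}$ is an equivalence \cite[Theorem 13.2.1]{SW}. So a point $\gamma$ of $\tilde H_b$ extends over $\infty$, where its value is an element $\bar\gamma\in J_b(\Q_p)$. By construction,
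\begin{equation}\label{eq:sp}
\spe(\gamma\cdot m)=\bar\gamma\cdot\spe(m).
\end{equation}

We say that $U$ \emph{represents} $\widehat\Mm$ if $U$ is a normal, flat, complete Noetherian local $\OO$-algebra with residue field $k$, if $\widehat\Mm=\Spd U$, and if $\LL$ comes from a cover of $\Spec U[1/p]$. We denote that cover also by $\LL$. By \cite[Prop. 18.4.1]{SW}, such a ring is unique.
\end{para}

\subsection{Straightening a formal curve}\label{ss:straight}

\begin{prop}\label{prop:straight}
Suppose that $U$ represents $\widehat\Mm$. Let $R$ and $g:R\to V$ be as in Proposition \ref{prop:functions}, and let $i:U\to R$ be a local $\OO$-homomorphism. Assume that the pull-back of the tautological shtuka to $\Spd V$ by $g\circ i$ is isomorphic to the constant shtuka $\sP_b$. Then there is an $\OO$-algebra homomorphism $\delta:U\to R_V$ such that:
\begin{itemize}
\item[i)] the constant term of $\delta(u)$ is $i(u)$, for all $u\in U$;
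\item[ii)] $\delta(\fm_U)\subset J$;
\item[iii)] the covers $\delta^*\LL$ and $i^*\LL$ of $\Spec R_V[1/p]$ are isomorphic.
\end{itemize}
\end{prop}

For example, let $U=R=W\lps q-1\rps$ be the deformation ring of an ordinary elliptic curve, with its Serre-Tate coordinate. Then $\delta(q)=q\cdot[g(q)]^{-1}$.

\begin{proof}
Let $m_g\in\widehat\Mm(\Spd V)$ be the point given by $g\circ i$. It restricts to $x_0$ at $t=0$. So an isomorphism of its shtuka with $\sP_b$ restricts at $t=0$ to an automorphism of $\sP_b$. Composing with the inverse of this automorphism, we may assume that it is the identity. The framing of $m_g$ now becomes an element $\gamma\in\tilde H_b(\Spd V)$ with
\[
m_g=\gamma\cdot x_0,\qquad \gamma|_{t=0}=1.
\]
Let $e$ be a rank one geometric point of $\Spd V$. Since $m_g(e)$ specializes to $x_0$, formula (\ref{eq:sp}) shows that $\overline{\gamma(e)}$ fixes $x_0$. It then also shows that $\gamma(e)^{-1}$ preserves $\widehat\Mm$. We obtain a morphism over $\Spd\OO$
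\[
\Delta:\Spd R\times\Spd V\longrightarrow\widehat\Mm=\Spd U,\qquad (m,e)\longmapsto\gamma(e)^{-1}\cdot m,
\]
where $m$ is viewed in $\widehat\Mm$ through $i$. By Proposition \ref{prop:functions} a), pull-back of functions along $\Delta$ gives $\delta:U\to R_V$. Property i) holds because $\gamma|_{t=0}=1$. On the graph of $g$, the map $\Delta$ is constant with value $x_0$. So ii) follows from Proposition \ref{prop:functions} b).

For iii), let $\Gamma$ be a finite quotient of $\Hh(\Z_p)$. Let $U'$ and $R'$ be the normalizations of $U$ and $R$ in the $\Gamma$-covers given by $\LL$ and $i^*\LL$. The ring $R'$ is finite over $R$, and is a product of rings as in Proposition \ref{prop:functions}. A change of framing does not change the shtuka. Hence the generic fiber of $\Delta$ lifts to a $\Gamma$-equivariant map
\[
(\Spd R')_\eta\times\Spd V\longrightarrow(\Spd U')_\eta.
\]
By Proposition \ref{prop:functions} a), this gives a $\Gamma$-equivariant homomorphism $U'\to R'_V=R'\otimes_RR_V$ which extends $\delta$. After inverting $p$, it defines a morphism of $\Gamma$-torsors over $R_V[1/p]$, hence an isomorphism. These isomorphisms are compatible as $\Gamma$ varies.
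\end{proof}

\subsection{Rigidity}

The next statement is a form of the full faithfulness of the crystalline Fontaine functor. Let $\Omega$ be an algebraically closed extension of $k$, and let $Z$ be a connected smooth rigid space over $\bE_\Omega=\bE\otimes_WW(\Omega)$.

\begin{prop}\label{prop:rigid}
Let $f,f':Z\to M\otimes\bE_\Omega$ be two morphisms.

a) If $f^*\LL\simeq f'^*\LL$, then $f'=j\circ f$ for some $j\in J_b(\Q_p)$.

b) Let $Q$ be a representation of $H$, and let $s$ be a global section of the $\Q_p$-local system attached to $f^*\LL$ and $Q$. Then the crystalline realizations of $s$ at the classical points of $Z$ are all equal to one element of $Q\otimes\bQ$.
\end{prop}

\begin{proof}
Completing the universal modification along the untilt, we obtain a trivialization of the $H$-torsor $f^*\LL\times^{\Hh(\Z_p)}H$ over the pro-\'etale sheaf $\BdR$. At a classical point, the Galois representation given by $f^*\LL$ is crystalline, its isocrystal is that of $b$ over $\Omega$, and the trivialization is the comparison isomorphism \cite[Ch. 10]{FF}.

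By \cite[Cor. 6.13, Cor. 6.19]{Sch}, $H^0(Z,\BdR)$ is the ring of analytic functions on $Z$ with zero differential. As $Z$ is smooth and connected, such a function is determined by its value at one classical point.

In b), the section $s$ gives an element of $Q\otimes H^0(Z,\BdR)$. Its value at a classical point is a $b\sigma$-invariant element of $Q\otimes W(\Omega)[1/p]$. By the Dieudonn\'e-Manin classification, such an element lies in $Q\otimes\bQ$. This shows b).

In a), the given isomorphism carries one trivialization into the other up to an element $j\in H(H^0(Z,\BdR))$. At a classical point, $j$ is an automorphism of the isocrystal of $b$. As before, it follows that $j\in J_b(\Q_p)$. Now $j\circ f$ and $f'$ classify the same torsor, with modifications which have the same completion along the untilt. At each geometric point the two modifications agree, since the Fargues-Fontaine curve is integral. As $Z$ is reduced, $f'=j\circ f$.
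\end{proof}

\section{Minimal models}

\subsection{Mapping property and uniqueness}

Models and integral points are as in \S\ref{ss:setup}. Base change to $\OO$ is faithfully flat and regular, so it takes models to models. We will often use that every $k$-point of a flat $\OO$-scheme of finite type lifts to an $\OO_F$-point, for some $F$.

Let $\sS$ be a model with generic fiber $Y$, and let $\theta$ be a function, with values in any set, on the integral points of $\sS$.

\begin{Definition}
The model $\sS$ is \emph{$\theta$-adapted} if $\theta(x)$ depends only on $\bar x$. It is \emph{$\theta$-minimal} if, in addition, the resulting function $\theta$ on $\sS(k)$ is not constant on any complete curve in $\sS\otimes k$.
\end{Definition}

\begin{thm}\label{thm:mapping}
Let $\sS$ be $\theta$-adapted.

a) Suppose that $\sS$ is $\theta$-minimal. Let $\sX$ be any model over the same base. Then $f:\sX[1/p]\to Y$ extends to $\sX\to\sS$ if and only if $f$ preserves integral points and $\sX$ is $(\theta\circ f)$-adapted.

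b) Conversely, if this mapping property holds for $\sS\otimes\OO$, then $\sS$ is $\theta$-minimal.
\end{thm}

\begin{proof}
a) The conditions are clearly necessary. Assume them, and let $\sY\subset\sX\times\sS$ be the schematic closure of the graph of $f$. We must show that $q:\sY\to\sX$ is an isomorphism, and we may work over $\OO$.

We first check that $q$ is proper, following \cite[\S 7]{P}. By Nagata's theorem, $\sY$ is open and schematically dense in a proper $\sX$-scheme $\bar\sY$. This is flat over $\OO$ and has the same generic fiber as $\sY$. A $k$-point of $\bar\sY$ lifts to an $\OO_F$-point, which gives an integral point $x$ of $\sX$. Since $f(x)$ is integral, $(x,f(x))$ extends to an $\OO_F$-point of $\sY$. By separatedness the two $\OO_F$-points agree. So $\bar\sY=\sY$.

The fiber of $q$ over $\bar x\in\sX(k)$ is now a proper closed subscheme of $\sS\otimes k$. Each of its $k$-points is the reduction of $f(x)$ for some lift $x$ of $\bar x$. So $\theta$ is constant on the fiber, which is therefore finite. Thus $q$ is finite and an isomorphism on generic fibers. As $\sY$ is flat and $\sX$ is normal, $q$ is an isomorphism.

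b) We work over $\OO$. Suppose that $\theta$ is constant on a complete curve $C$. In the local ring of $\sS$ at the generic point of $C$, choose a prime ideal which is maximal among those not containing $p$. The quotient has dimension one. So the closure of this prime is a flat relative curve over $\OO$ which contains $C$. Let $\sX_1$ be its normalization, and let $C_1\subset\sX_1$ be a complete curve over $C$. After blowing up a regular closed point of $\sX_1$ on $C_1$, we may assume that $C_1$ is not the only component of the special fiber.

Embed $\sX_1$ in a normal projective flat curve over $\OO$. Over a Henselian base, any proper subset of the set of components of the special fiber of such a curve can be contracted \cite[Theorem 8.3.36]{Liu}. Contract $C_1$ and remove the boundary. We obtain a model $\sX$ and a proper morphism $\sX_1\to\sX$ whose only non-trivial fiber is $C_1$. The map $f:\sX[1/p]=\sX_1[1/p]\to Y$ preserves integral points, and $\sX$ is $(\theta\circ f)$-adapted. But $f$ does not extend, because $C_1\to\sS$ is not constant.
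\end{proof}

Applying a) to the identity of $Y$, we obtain:

\begin{cor}\label{cor:unique}
Let $\sS$ be $\theta$-minimal, and let $\sS'$ be a $\theta$-adapted model of $Y$ with the same integral points. Then the identity of $Y$ extends uniquely to $\sS'\to\sS$. This is an isomorphism if $\sS'$ is also $\theta$-minimal.\qed
\end{cor}

\begin{para}
Let $\sS$ be a model over $\OO$. An open subset of the adic space $Y^{\rm an}$ is \emph{Berkovich open} if it is stable under specialization. The \emph{tube} of $\bar x\in\sS(k)$ is $\Spf(\hat\OO_{\sS,\bar x})_\eta$, and it is Berkovich open. Its ring of functions bounded by $1$ is $\hat\OO_{\sS,\bar x}$ \cite[Theorem 7.4.1]{dJ}; in particular, it is connected. So the next result recovers both $\sS(k)$ and the completed local rings from $\theta$.
\end{para}

\begin{prop}\label{prop:tubes}
Let $\sS$ be $\theta$-minimal. The tubes are the maximal non-empty connected Berkovich open subsets of $Y^{\rm an}$ whose classical points are integral and all have the same value of $\theta$.
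\end{prop}

\begin{proof}
The tubes are pairwise disjoint and have these properties. So it is enough to show that any $\mathcal T$ with these properties is covered by tubes. Choose a flat compactification $\bar\sS$ of $\sS$, with specialization map $\spe:Y^{\rm an}\to\bar\sS\otimes k$. Let $y\in\mathcal T$ have rank one, let $\Xi$ be the closure of $\spe(y)$, and let $\bar x\in\Xi(k)$.

By composing valuations, we find a specialization $y'$ of $y$ with $\spe(y')=\bar x$. It lies in $\mathcal T$. A quasi-compact open neighborhood of $y'$ in $\mathcal T$ is the generic fiber of an open subset of an admissible formal blow-up of $\bar\sS$. This open subset has a point over $\bar x$, hence a closed point over $\bar x$. So $\bar x$ is the reduction of a classical point of $\mathcal T$.

It follows that the complete variety $\Xi$ lies in $\sS$ and that $\theta$ is constant on it. Hence $\Xi$ is a point, and $y$ and its specializations lie in its tube.
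\end{proof}

\subsection{Versal models are minimal}

Let $Y$ and $\Ll$ be as in \S\ref{ss:dR}, with $Y$ of pure dimension $d=\dim X_\mu$. Let $\iota:\Gg\to\Hh$ be either the identity, or a closed immersion into $\Hh=\GL_n$ which takes $\mu$ to a conjugate of a standard minuscule cocharacter. The following notion collects what we use from the definitions in \cite{P} and \cite{PR}.

\begin{Definition}\label{def:versal}
A model $\sS$ of $Y$ over $\OO$ is \emph{versal} if there is a $\Gg$-crystal $P$ over $(\sS\otimes k)^{\rm perf}$ with the following properties. Let $\bar x\in\sS(k)$ and $R=\hat\OO_{\sS,\bar x}$, write $P_{\bar x}\simeq P_b$, and let $\widehat\Mm$ be the formal completion of $\Mm^{\rm int}_{\Hh,\iota(b),\iota(\mu)}$ at the base point.
\begin{itemize}
\item[(V1)] We have $\ell(x)=\ell(b)$ for every integral point $x$ with reduction $\bar x$.
\item[(V2)] A ring $U$ represents $\widehat\Mm$, and there is a surjection $i:U\to R$ of $\OO$-algebras with $i^*\LL\simeq\iota_*\Ll$ over $R[1/p]$.
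\item[(V3)] For every local $\OO$-homomorphism $g:R\to V$, the pull-back of the tautological shtuka by $g\circ i$ is isomorphic to the shtuka over $\Spd V$ given by the crystal $\iota_*g^*P$.
\end{itemize}
\end{Definition}

\begin{thm}\label{thm:versal}
If the canonical bundle $\omega_Y$ is ample, then every versal model of $Y$ is $\ell$-minimal.
\end{thm}

The proof occupies the rest of this section. By (V1), the model $\sS$ is $\ell$-adapted. Suppose that $\ell$ is constant on a complete curve. Applying Proposition \ref{prop:curve} to its normalization, we obtain a non-constant map $C\to\sS\otimes k$ and an element $b$. The fiber of $P$ at every point of $C(k)$ is isomorphic to $P_b$. So the same $M$ and $U$ serve for all these points. Choose $u_1,\dots,u_s$ which, with $\pi$, generate $\fm_U$.

\begin{para}\label{par:expand}
\emph{Expansions at the generic point.} Let $\Omega$ be as in \S\ref{ss:places}, and let $\zeta\in\sS(\Omega)$ be the image of the generic point of $C$. Let $B$ be the completed local ring of $\sS\otimes_\OO\OO_\Omega$ at $\zeta$. It is normal, since $\OO\to\OO_\Omega$ is regular and $\OO_\Omega$ is excellent. So $Z=\Spf(B)_\eta$ is a connected open subspace of $(Y\otimes\bE_\Omega)^{\rm an}$.

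Let $\nu$ be a place, with underlying point $c$. Let $\bar x$ be the image of $c$ and put $R=\hat\OO_{\sS,\bar x}$. The curve gives $g:R\to k\lps t\rps\subset V$, with $g(\fm)\neq0$. Choose an affine neighborhood $\Spec D$ of $\bar x$, and write $D=\OO[x_1,\dots,x_n]/I$ with all $x_i$ vanishing at $\bar x$. The coordinates of $\zeta$ are the elements $g(x_i)$ of $V_\nu$. Hence $B=\OO_\Omega\lps y_1,\dots,y_n\rps/(I)$, with $y_i=x_i-[g(x_i)]$. By (\ref{eq:RV}), there is a homomorphism
\[
R_V\longrightarrow B
\]
which extends the natural maps on $D$ and on $\OO_V$, and for which $JB=\fm_B$.

By (V3) and the choice of $C$, Proposition \ref{prop:straight} gives $\delta:U\to R_V$. Let $\delta_\nu:U\to B$ be the composite. It is local, by ii), and so defines
\[
f_\nu:Z\longrightarrow\Spf(U)_\eta\otimes\bE_\Omega\subset M\otimes\bE_\Omega.
\]
By iii) and (V2), we have $f_\nu^*\LL\simeq\iota_*\Ll|_Z$.

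The $V$-module $J/(\pi,J^2)$ is generated by the $y_i$, and its relations are given by the Jacobian matrix of $I$ evaluated at $g$. So taking constant terms identifies its reduction modulo the maximal ideal of $V$ with $\fm/(\pi,\fm^2)$. By i) and the surjectivity of $i$, the elements $\delta(u_j)$ generate this reduction. By Nakayama's lemma,
\[
J=(\pi,\delta(u_1),\dots,\delta(u_s))+J^2.
\]
This has two consequences. First, $\pi$ and the $\delta_\nu(u_j)$ generate $\fm_B$, so $f_\nu$ is a closed immersion of $Z$ in $\Spf(U)_\eta\otimes\bE_\Omega$. Second, as $R_V=\OO_V+J$, we can expand any $h\in D$ modulo higher and higher powers of $J$. We obtain an identity in $B$:
\begin{equation}\label{eq:expand}
h=h_\nu\bigl(\delta_\nu(u_1),\dots,\delta_\nu(u_s)\bigr),\qquad h_\nu\in(\OO\otimes_WW(V_\nu))\lps X_1,\dots,X_s\rps.
\end{equation}
\end{para}

\begin{lemma}\label{lem:constant}
There are a finite extension $F/\bE$, a point $z\in Z(F_\Omega)$ and a non-zero $\xi\in\bigwedge^dT_zZ$ with the following property. For every place $\nu$, the point $f_\nu(z)$ lies in $M(F)$, and the image of $\xi$ under $df_\nu$ is rational over $F$.
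\end{lemma}

\begin{proof}
By Proposition \ref{prop:rigid} a), any two of the maps $f_\nu$ differ by an element of $J_{\iota(b)}(\Q_p)$, which is an automorphism of $M$ over $\bE$. So it is enough to treat one $\nu$.

We claim that $f_\nu$ factors through $N\otimes\bE_\Omega$, where $N\subset\Spf(U)_\eta$ is a smooth closed subspace of pure dimension $d$, defined over $\bE$. If $\iota$ is the identity, take $N=\Spf(U)_\eta$. Otherwise, write $G\subset\GL_n$ as the stabilizer of a finite family of tensors $s_a$. These give global sections of the local systems attached to $f_\nu^*\LL\simeq\iota_*\Ll|_Z$. By Proposition \ref{prop:rigid} b), their crystalline realizations $s_{a,0}$ do not depend on the point of $Z$ and are defined over $\bQ$. The elements of $\GL_n$ which take $(s_a)$ to $(s_{a,0})$ form a $G$-torsor over $\bQ$; it is non-empty by the comparison isomorphism. Twisting $X_\mu$ by this torsor gives a smooth closed subvariety $X'$ of the Grassmannian over $\bE$, of dimension $d$. Since $\Ll$ is de Rham of type $\mu$, the Hodge filtration at each classical point of $Z$ lies in $X'$. We take for $N$ the inverse image of $X'$ under the period map, which is \'etale. As $Z$ is reduced, the claim follows.

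Now $f_\nu$ is a closed immersion between the smooth spaces $Z$ and $N\otimes\bE_\Omega$ of the same dimension. So its image is open and closed. Let $N_0$ be a connected component of $N$ whose base change meets the image, and choose a finite Galois extension $F/\bE$ with $N_0(F)\neq\emptyset$. The Galois group permutes the components of $N_0\otimes F$ transitively, so each has an $F$-point. A connected rigid space with a rational point is geometrically connected \cite[Theorem 3.2.1]{Co}. Hence the base change to $F_\Omega$ of one of these components is contained in the image of $Z\otimes F_\Omega$. We obtain $r\in N(F)$ and $z\in Z(F_\Omega)$ with $f_\nu(z)=r$. Then $T_zZ=T_rN\otimes_FF_\Omega$, and we take for $\xi$ a generator of $\bigwedge^dT_rN$.
\end{proof}

\begin{para}
\emph{End of the proof.} Let $z$ and $\xi$ be as in the lemma, and let $\alpha\in H^0(Y,\omega_Y^{\otimes m})$. We claim that the element $\alpha(\xi^{\otimes m})$ of $F_\Omega$ lies in $F$.

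Fix $\nu$, and let $D$ be as in \S\ref{par:expand}. By the lemma, the values $\delta_\nu(u_j)(z)$ lie in the maximal ideal of $\OO_F$, and
\[
\bigl(d\delta_\nu(u_{j_1})\wedge\dots\wedge d\delta_\nu(u_{j_d})\bigr)(\xi)\in F
\]
for all $j_1,\dots,j_d$. At these values, the series $h_\nu$ of (\ref{eq:expand}) and their partial derivatives converge in the $p$-adically complete ring $\OO_F\otimes_WW(V_\nu)$. Therefore
\[
(h_0\,dh_1\wedge\dots\wedge dh_d)(\xi)\in F\otimes_WW(V_\nu)\qquad\text{for all } h_0,\dots,h_d\in D.
\]
Over $D[1/p]$, the section $\alpha$ is an $\bE$-linear combination of $m$-fold products of such forms. So $\alpha(\xi^{\otimes m})\in F\otimes_WW(V_\nu)$. This holds for all $\nu$, and the claim follows from Lemma \ref{lem:places}.

As $\omega_Y$ is ample, there are sections $\alpha_0,\dots,\alpha_e$ of some $\omega_Y^{\otimes m}$ which define an immersion of $Y$ in $\mathbb P^e$. By the claim, the image of $z$ is rational over $F$. So the point of $Y(F_\Omega)$ given by $z$ lies in $Y(F)$. The homomorphism $D\to\OO_{F_\Omega}$ given by $z$ then takes values in $\OO_F$, and its reduction takes values in $k$. But this reduction is $\zeta$, and $C\to\sS$ is not constant. This contradiction proves Theorem \ref{thm:versal}.\qed
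\end{para}

\section{Canonical integral models}

\subsection{The displacement on a Shimura variety}

\begin{para}\label{par:level}
We return to the notations of \S\ref{ss:setup}. Let $G^c$ be the quotient of $G$ by the smallest central torus such that the center of the quotient has equal split ranks over $\Q$ and $\mathbb R$. Let $\Gg$ and $\Gg^c$ be the parahoric group schemes of $G_{\Q_p}$ and $G^c_{\Q_p}$ defined by $\ff$. Put
\[
\eK^\circ=\Gg(\Z_p)\eK^p,\qquad \eK'=\eK\cap\eK^\circ.
\]
We take $\eK^p$ so small that $\eK$ and $\eK^\circ$ are neat. The tower of levels at $p$ gives a $\Gg^c(\Z_p)$-cover $\Ll$ of $\Sh_{\eK^\circ}$. It is de Rham, of the type given by the Hodge cocharacter (\cite{LZ}, see \cite[\S 4.1]{PR}, \cite{DY}). So \S\ref{ss:dR}, applied to $\Gg^c$, defines $\ell$ on $\Sh_{\eK^\circ}$, with values in $\{0,\dots,d\}$.

We pull $\ell$ back to $\Sh_{\eK'}$. The group $\eK_p$ normalizes $\Gg$, and translation by an element of $\eK_p$ changes $b_x$ by conjugation with that element. By (\ref{eq:inv}), $\ell$ is invariant under $\eK/\eK'$, and so it descends to $\Sh_\eK$.
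\end{para}

\begin{proof}[Proof of Theorem \ref{thmA}]
Conditions (B) and (C) say that the model is $\ell$-minimal, and (A) prescribes its integral points. Apply Corollary \ref{cor:unique}.
\end{proof}

\subsection{Parahoric level}

\begin{para}
Let $\eK_p=\Gg(\Z_p)$. We recall the two earlier definitions, omitting the requirements that we do not use. Both concern a system of models $\sS_\eK$, for varying $\eK^p$, such that:
\begin{itemize}
\item[(1)] the transition maps of the $\Sh_\eK$ extend to finite \'etale maps;
\item[(2)] for every discrete valuation ring $A$ of mixed characteristic over the base, the limit $\sS_{\eK_p}$ satisfies $\sS_{\eK_p}(A)=\sS_{\eK_p}(A[1/p])$.
\end{itemize}
In \cite[\S 1.2]{P} it is assumed that $p>2$, that $G=G^c$, and that there is a suitable closed immersion $\iota:\Gg\hookrightarrow\GL_n$, which takes $\mu$ to a conjugate of a standard minuscule cocharacter. The third condition is:
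\begin{itemize}
\item[(3$_{\rm D}$)] the $p$-adic completion of $\sS_\eK$ carries a locally universal $(\Gg,\{\mu\})$-display which is associated with $\Ll$.
\end{itemize}
In \cite[Conjecture 4.2.2]{PR}, extended to $G\neq G^c$ in \cite[Definition 4.3]{DY}, the third condition is:
\begin{itemize}
\item[(3$_{\rm S}$)] the shtuka of $\Ll$ extends to a $\Gg^c$-shtuka $\sP$ over $\sS_\eK$. For each $\bar x\in\sS_\eK(k)$, with $\sP_{\bar x}\simeq\sP_b$, there is an isomorphism $\widehat\Mm\simeq\Spd\hat\OO_{\sS_\eK\otimes\OO,\bar x}$ which identifies the tautological shtuka with $\sP$. Here $\Mm=\Mm^{\rm int}_{\Gg^c,b,\mu}$.
\end{itemize}
\end{para}

\begin{prop}\label{prop:compare}
Each of {\rm (3$_{\rm D}$)} and {\rm (3$_{\rm S}$)} implies that $\sS_\eK\otimes\OO$ is versal.
\end{prop}

\begin{proof}
Assume (3$_{\rm S}$). Over a perfect $k$-scheme, shtukas with leg at $p=0$ are equivalent to crystals (\cite[Theorem 7.14]{GIZ}, \cite{Gu}). So $\sP$ gives a crystal $P$ over the perfection of the special fiber. Take for $\iota$ the identity, and $U=R$. Then (V2) and (V3) are immediate. An integral point $x$ with reduction $\bar x$ is a point of $\widehat\Mm$, so it specializes to $x_0$. By \S\ref{par:sp}, its Breuil-Kisin-Fargues module reduces to $P_b$. This gives (V1).

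Assume (3$_{\rm D}$). The display has an underlying $\Gg$-torsor over the Witt vectors, with a Frobenius after inverting $p$ \cite[\S 4.2]{P}. By base change, it gives $P$. That it is associated with $\Ll$ means the following \cite[\S\S 6.1, 6.2]{P}. Over each $R$, it comes from a Dieudonn\'e display $\mathcal D$. The $p$-divisible group $\mathscr G$ of $\mathcal D(\iota)$ has Tate module $\iota_*\Ll$. Moreover, at each integral point $x$, the display $x^*\mathcal D$ is the one obtained from the Breuil-Kisin $\Gg$-module of $x^*\Ll$.

The base change of that Breuil-Kisin module to $A_{\rm inf}$ is the module of \S\ref{ss:dR}, by \cite[Prop. 4.34]{BMS}. It has the same reduction to $W$ as $x^*\mathcal D$, by \cite[\S 5.4]{P}. This gives (V1).

For $\Hh=\GL_n$, the sheaf $\Mm$ is a Rapoport-Zink space, and the tautological shtuka is that of the universal $p$-divisible group \cite[Theorem 25.1.2]{SW}. So $\widehat\Mm$ is represented by the universal deformation ring $U$ of $\mathscr G\otimes k$ over $\OO$. Let $i:U\to R$ classify $\mathscr G$. Local universality implies that $i$ is surjective; see \cite[\S 4.5 and the proof of Prop. 6.3.1]{P}.\footnote{The rigid sections in \cite{P} are defined by means of \cite[Lemma 3.1.9]{KP}, which is corrected in \cite{KPZ}. The surjectivity of $i$ is the only consequence of local universality that we use. It is also the one used in the uniqueness proof of \cite{P}.} This gives (V2). Finally, the shtuka of the $p$-divisible group $g^*\mathscr G$ over the perfect ring $V$ is given by its Dieudonn\'e module. This is the base change of $\mathcal D(\iota)$ to $W(V)$, by \cite[\S 4.4]{P}, and (V3) follows.
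\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
The ring $\OO_F$ is strictly Henselian. So by (1), an $\OO_F$-point of $\sS_\eK$ lifts to $\sS_{\eK_p}$, and integral points are good. By (2), good points are integral. This is (A). As $\eK$ is neat, the canonical bundle of $\Sh_\eK$ is ample, by the theorem of Baily and Borel (\cite{BB}, \cite[Prop. 3.4]{Mu}). So (B) and (C) follow from Proposition \ref{prop:compare} and Theorem \ref{thm:versal}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
Part a) follows from Theorem \ref{thm:mapping}, and part b) from Proposition \ref{prop:tubes}. The EKOR strata are the loci where the EKOR type of $P_{\bar x}$ is constant. By (V1) and \S\ref{par:disp}, $\ell$ is constant on each of them, which gives c).
\end{proof}

\subsection{Arbitrary level}

\begin{prop}\label{prop:level}
Suppose that $\Sh_{\eK^\circ}$ has a model $\sS^\circ$ which satisfies {\rm (A), (B), (C)}. If $\eK\subset\eK^\circ$, or if $\sS^\circ$ is quasi-projective, then $\Sh_\eK$ has such a model.
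\end{prop}

\begin{proof}
The group $\eK^p$ acts transitively on the lifts of a point to the prime-to-$p$ tower. So if one lift is defined over a finite extension of $\bE$, then all are. The maps between the towers for $\eK'$, $\eK^\circ$ and $\eK$ have finite fibers. Hence a point of $\Sh_{\eK'}$ is good if and only if its image in $\Sh_{\eK^\circ}$ is good, and likewise for $\Sh_\eK$.

Let $\sS'$ be the normalization of $\sS^\circ$ in $\Sh_{\eK'}$. It is finite over $\sS^\circ$, so it satisfies (A), (B) and (C). This settles the case $\eK\subset\eK^\circ$. In general, the finite group $\eK/\eK'$ acts on $\sS'$, by Theorem \ref{thm:mapping}. If $\sS^\circ$ is quasi-projective, the quotient $\sS$ is a model of $\Sh_\eK$. The map $\sS'\to\sS$ is finite and surjective, and its fibers on $k$-points are orbits. As $\ell$ is invariant, the three conditions pass to $\sS$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corD}]
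For data of abelian type, models with (1), (2) and (3$_{\rm S}$) exist at every prime and every parahoric level, by \cite[Theorem D]{MW}. They are obtained from Siegel moduli schemes by normalization and finite quotients, and so are quasi-projective. Apply Theorem \ref{thmB} and Proposition \ref{prop:level}.
\end{proof}

\section{Limits of the characterization}

\subsection{}
We first show that (C) cannot be replaced by a condition on singularities.

\begin{prop}\label{prop:blowup}
For every $p$ there is a Shimura curve with parahoric level which has two non-isomorphic systems of models with the following properties. They satisfy {\rm (1), (2), (A)} and {\rm (B)}, the prime-to-$p$ Hecke action and the shtuka extend to them, and they are \'etale locally isomorphic to the local model.
\end{prop}

\begin{proof}
Let $G$ be the multiplicative group of an indefinite quaternion algebra over $\Q$ which is ramified at $p$, and let $\eK_p$ be maximal compact. The canonical models $\sS_\eK$ are those of Drinfeld. They are proper, regular and semi-stable, and the local model is a regular semi-stable curve with one node. By the theorem of \v Cerednik and Drinfeld \cite{BC}, they are uniformized by copies of the formal upper half plane $\widehat{\mathbf\Omega}$, and the Hecke action only permutes the copies.

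The set $\widehat{\mathbf\Omega}(\mathbb F_{p^2})\smallsetminus\widehat{\mathbf\Omega}(\mathbb F_p)$ consists of smooth points, finitely many on each component. It is stable under $\GL_2(\Q_p)$ and under Frobenius. Its images are non-empty finite sets of smooth closed points of the special fibers of the $\sS_\eK$, compatible with pull-back in the tower and with the Hecke action. Let $\sS'_\eK$ be the blow-up of $\sS_\eK$ at these points. It is again proper, regular and semi-stable. The transition maps are finite \'etale, the Hecke action lifts, and (B) and the shtuka are inherited from $\sS_\eK$. But the special fiber of $\sS'_\eK$ has more components than that of $\sS_\eK$.
\end{proof}

\subsection{}
Next we ask which functions could replace $\ell$ in Corollary \ref{corC} a). By Theorem \ref{thm:mapping}, over $\OO$ these are exactly the functions on $\sS_\eK(k)$ which are not constant on any complete curve. The Newton point and the Kottwitz-Rapoport type do not qualify, even when taken together. Indeed, for a Siegel variety of genus at least $2$ with hyperspecial level, both are constant on the supersingular locus, which is proper of positive dimension.

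The function $\ell$ takes at most $d+1$ values, and its level sets on a canonical model are locally closed, by \S\ref{par:flag}. One cannot do with fewer values:

\begin{prop}\label{prop:values}
Let $\sS$ be a projective model of relative dimension $d$. Suppose that $\sS$ is $\theta$-minimal and that the level sets of $\theta$ in $\sS(k)$ are locally closed. Then $\theta$ takes at least $d+1$ values.
\end{prop}

\begin{proof}
We may assume that there are finitely many values. We show by induction that $\theta$ takes at least $n+1$ values on each irreducible closed subset $\Xi\subset\sS\otimes k$ of dimension $n$. This is clear for $n=0$, so let $n\geq1$. One level set meets $\Xi$ in a dense subset $\Xi^0$, which is open in $\Xi$ because it is locally closed. Suppose that the complement had no component of dimension $n-1$. Then the intersection of $\Xi$ with $n-1$ general hyperplanes would give a complete curve in $\Xi^0$, contrary to minimality. So such a component exists. On it, $\theta$ takes at least $n$ values, all different from its value on $\Xi^0$.
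\end{proof}

\begin{thebibliography}{DHKZ}

\bibitem[An]{An} J. Ansch\"utz, \emph{Extending torsors on the punctured ${\rm Spec}(A_{\rm inf})$}, J. Reine Angew. Math. 783 (2022).

\bibitem[AGLR]{AGLR} J. Ansch\"utz, I. Gleason, J. Louren\c co, T. Richarz, \emph{On the $p$-adic theory of local models}, arXiv:2201.01234.

\bibitem[BB]{BB} W. Baily, A. Borel, \emph{Compactification of arithmetic quotients of bounded symmetric domains}, Ann. of Math. 84 (1966).

\bibitem[BMS]{BMS} B. Bhatt, M. Morrow, P. Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 128 (2018).

\bibitem[BC]{BC} J.-F. Boutot, H. Carayol, \emph{Uniformisation $p$-adique des courbes de Shimura: les th\'eor\`emes de \v Cerednik et de Drinfeld}, Ast\'erisque 196--197 (1991).

\bibitem[CS]{CS} A. Caraiani, P. Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).

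\bibitem[Co]{Co} B. Conrad, \emph{Irreducible components of rigid spaces}, Ann. Inst. Fourier 49 (1999).

\bibitem[DHKZ]{DHKZ} P. Daniels, P. van Hoften, D. Kim, M. Zhang, \emph{On a conjecture of Pappas and Rapoport}, arXiv:2403.19771.

\bibitem[DY]{DY} P. Daniels, A. Youcis, \emph{Canonical integral models of Shimura varieties of abelian type}, arXiv:2402.05727.

\bibitem[dJ]{dJ} A. J. de Jong, \emph{Crystalline Dieudonn\'e module theory via formal and rigid geometry}, Publ. Math. IH\'ES 82 (1995).

\bibitem[EvdG]{EvdG} T. Ekedahl, G. van der Geer, \emph{Cycle classes of the E-O stratification on the moduli of abelian varieties}, Progr. Math. 269 (2009).

\bibitem[FF]{FF} L. Fargues, J.-M. Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque 406 (2018).

\bibitem[Ga]{Ga} F. Gatine, \emph{Pointwise to global good reduction problems}, arXiv:2610.36291.

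\bibitem[Gl]{Gl} I. Gleason, \emph{On the geometric connected components of moduli spaces of $p$-adic shtukas and local Shimura varieties}, arXiv:2107.03579.

\bibitem[GIZ]{GIZ} I. Gleason, A. Ivanov, F. Zillinger, \emph{Meromorphic vector bundles on the Fargues-Fontaine curve}, arXiv:2307.00887.

\bibitem[G\"u]{Gu} A. G\"uthge, \emph{Perfect-prismatic $F$-crystals and $p$-adic shtukas in families}, arXiv:2307.01108.

\bibitem[HR]{HR} X. He, M. Rapoport, \emph{Stratifications in the reduction of Shimura varieties}, Manuscripta Math. 152 (2017).

\bibitem[IKY]{IKY} N. Imai, H. Kato, A. Youcis, \emph{The prismatic realization functor for Shimura varieties of abelian type}, arXiv:2310.08472.

\bibitem[Ki]{Ki} M. Kisin, \emph{Integral models for Shimura varieties of abelian type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[KP]{KP} M. Kisin, G. Pappas, \emph{Integral models of Shimura varieties with parahoric level structure}, Publ. Math. IH\'ES 128 (2018).

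\bibitem[KPZ]{KPZ} M. Kisin, G. Pappas, R. Zhou, \emph{Integral models of Shimura varieties with parahoric level structure, II}, arXiv:2409.03689.

\bibitem[Liu]{Liu} Q. Liu, \emph{Algebraic geometry and arithmetic curves}, Oxford University Press, 2002.

\bibitem[LZ]{LZ} R. Liu, X. Zhu, \emph{Rigidity and a Riemann-Hilbert correspondence for $p$-adic local systems}, Invent. Math. 207 (2017).

\bibitem[MY]{MY} K. Madapusi, A. Youcis, \emph{On canonicity for integral models of Shimura varieties with hyperspecial level}, arXiv:2604.06442.

\bibitem[MW]{MW} S. Mao, P. Wu, \emph{Canonical extensions of $p$-adic shtukas on toroidal compactifications of Shimura varieties}, arXiv:2605.30086.

\bibitem[Mi]{Mi} J. S. Milne, \emph{The points on a Shimura variety modulo a prime of good reduction}, in: The zeta functions of Picard modular surfaces, Montr\'eal, 1992.

\bibitem[Mu]{Mu} D. Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. 42 (1977).

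\bibitem[Oo]{Oo} F. Oort, \emph{A stratification of a moduli space of abelian varieties}, Progr. Math. 195 (2001).

\bibitem[P]{P} G. Pappas, \emph{On integral models of Shimura varieties}, arXiv:2003.13040.

\bibitem[PR]{PR} G. Pappas, M. Rapoport, \emph{$p$-adic shtukas and the theory of global and local Shimura varieties}, Camb. J. Math. 12 (2024).

\bibitem[Sch]{Sch} P. Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013).

\bibitem[SW]{SW} P. Scholze, J. Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Studies 207, 2020.

\bibitem[SYZ]{SYZ} X. Shen, C.-F. Yu, C. Zhang, \emph{EKOR strata for Shimura varieties with parahoric level structure}, Duke Math. J. 170 (2021).

\bibitem[VZ]{VZ} A. Vasiu, T. Zink, \emph{Purity results for $p$-divisible groups and abelian schemes over regular bases of mixed characteristic}, Doc. Math. 15 (2010).

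\bibitem[Zhu]{Zhu} X. Zhu, \emph{Affine Grassmannians and the geometric Satake in mixed characteristic}, Ann. of Math. 185 (2017).

\end{thebibliography}

\end{document}
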